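# Gaps between the levels of the quantum Ising chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the energy levels of a long Ising chain in a uniform transverse field have an exponential gap distribution, for almost every field strength and at every finite non-zero temperature. This confirms the Berry–Tabor conjecture, away from the centre of the spectrum, for a spin chain without disorder. The main step uses the Borsuk–Ulam theorem to bound the tangencies between levels as functions of the field. Adding one fermion then exhibits the local level process as a thinning of a denser one, and this leads to the Poisson law.

**§1.** Berry and Tabor [1] conjectured that the levels of a generic integrable quantum system are spaced like the points of a Poisson process. For spin chains this has become a standard numerical test of integrability [17], but little has been proved. The pair correlation is known to be Poissonian for various flat tori and boxes [8, 11, 14, 19], and for the three-particle Sutherland model [13]. For chains of free fermions, whose levels are the subset sums of the one-particle energies, Cunden, Maltsev and Mezzadri [6] proved that the level density is Gaussian and observed exponential gaps numerically. Riddell and Bertini [18] report similar numerics, while showing that the higher moments of the spectral form factor are not those of independent levels. Poisson convergence is known for subset sums of independent random weights [3] and for other disordered systems [5].

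Here we treat the transverse-field Ising chain, whose $2^N$ levels depend on a single coupling constant. As far as we know, this is the first proof of an exponential gap distribution for a spin chain with homogeneous couplings.

**§2.** Let $J,h>0$, and consider the Hamiltonian
$$H=-\frac J2\sum_{i=1}^{N-1}\sigma_i^x\sigma_{i+1}^x-\frac h2\sum_{i=1}^N\sigma_i^z$$
on $(\mathbb C^2)^{\otimes N}$. It commutes with $\prod_i\sigma_i^z$. Let $\Lambda_1\le\Lambda_2\le\dots$ be its eigenvalues in either eigenspace of this operator. For $\beta\in\mathbb R$, put $Z=\operatorname{tr}e^{-\beta H}$, and let $\bar E$ and $v^2$ be the mean and variance of the energy in the state $e^{-\beta H}/Z$. We will see that the density of the $\Lambda_k$ near $\bar E$ is
$$\rho(E)=\frac{Ze^{\beta E}}{2\sqrt{2\pi}\,v},$$
which is exponentially large in $N$. Throughout, $A$ denotes a compact interval of positive length.

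**Theorem 1.** *There is a null set $\mathcal N\subset(0,\infty)$ such that, for $h/J\notin\mathcal N$ and all $\beta\ne0$, $A$ and $s\ge0$,*
$$\lim_{N\to\infty}\frac{|\{k:\Lambda_k\in\bar E+A,\ \rho(\Lambda_k)(\Lambda_{k+1}-\Lambda_k)>s\}|}{|\{k:\Lambda_k\in\bar E+A\}|}=e^{-s}.$$

This is a consequence of the following statement on the whole local process.

**Theorem 2.** *Under the same assumptions, let $u$ be uniformly distributed in $\bar E+A$. Then $\{\rho(u)(\Lambda_k-u)\}_k$ converges in distribution to the Poisson process of intensity one.*

**§3.** We scale $H$ so that $\max(J,h)=1$, and may assume $t=\min(J,h)<1$. By the Jordan–Wigner transformation [12, 16], the eigenvalues are
$$E_n(t)=\sum_j(n_j-\tfrac12)\,\omega_j(t),\qquad n\in\{0,1\}^N,\tag{1}$$
where the $\omega_j$ are the singular values of the $N\times N$ bidiagonal matrix with $h$ on the diagonal and $J$ above it. The two sectors correspond to the parity of $\sum_jn_j$. The substitution $n_j\mapsto1-n_j$ reverses the spectrum, so we assume $\beta>0$. Under the Gibbs measure $\mu(n)=e^{-\beta E_n}/Z$ the $n_j$ are independent, with $\mu(n_j=1)=(1+e^{\beta\omega_j})^{-1}$.

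From now on $t$ lies in a fixed compact interval $T\subset(0,1)$, $\beta$ lies in a fixed compact subset of $(0,\infty)$, and $N$ is large. Constants $c,C>0$ may depend on these sets. We put
$$P=\lceil\log^3N\rceil,\qquad\ell_0=P^{12},$$
and write $t_I$ for the left endpoint of an interval $I$.

Each root $k\in(0,\pi)$ of $h\sin((N+1)k)+J\sin(Nk)=0$ gives a singular value $|1+te^{ik}|$. Take $M=N+1$ and the upper sign if $h=1$, and $M=N$ and the lower sign if $J=1$. With $\kappa_j=\pi j/M$, we obtain
$$\omega_j=|1+te^{ik_j}|,\qquad k_j=\kappa_j\pm M^{-1}\arg(1+te^{ik_j}),\qquad1\le j<M.$$
If $J=1$ there is one further singular value, $\omega_0=t^N/\prod_{j\ge1}\omega_j$.

For complex $a,b$ with $|a|,|b|\le1-N^{-2/3}$, the map
$$\theta\mapsto\pm(2iM)^{-1}\big(\log(1+ae^{i\theta})-\log(1+be^{-i\theta})\big)$$
is a contraction of the disc $|\theta|\le N^{-3/4}$. At its fixed point set
$$F(a,b)=(1+ae^{i\theta})^{1/2}(1+be^{-i\theta})^{1/2}.$$
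This function is holomorphic, symmetric, non-zero and bounded by $2$. For $j\geq 1$ we have $\omega_j(t)=\omega(t,\kappa_j)$, where $\omega(t,\kappa)=F(te^{i\kappa},te^{-i\kappa})$. When $J=1$, the identity $\sum_j\omega_j^2=Nt^2+N-1$ gives $\omega_0=O(\sqrt N)$ also for complex $t$. So, for $|\eta_j|\le2$, the function $g_\eta=\sum_j\eta_j\omega_j$ is holomorphic and $O(N)$ in $|t|\le1-N^{-2/3}$.

**§4.** Let $\Omega\subset T$ be a dyadic interval with $1/(2N)<|\Omega|\le1/N$. The modes in $\mathcal M=\{1,\dots,\lfloor N^{3/4}\rfloor\}$ have energy $\omega_j=1+t+O(N^{-1/2})$. Define $p$ and $S$, at $t=t_\Omega$, by
$$p=(1+e^{\beta(1+t)})^{-1}<\tfrac12,\qquad2^S=\rho(\bar E).$$
Then $cN\le S\le N$. On $\Omega$, both $\log\rho(\bar E)$ and $E_n-\bar E$ vary by $O(1)$.

We need to allow one doubly occupied mode. Let $e$ range over $0$ and the unit vectors $e_j$, $j\in\mathcal M$. Let $\mathcal F$ be the set of $n\in\bigcup_e(\{0,1\}^N+e)$ with $|E_n-\bar E|\le\log^2N$ at $t_\Omega$, where $E_n$ is still defined by (1). With $\mu$ taken at $t_\Omega$, each configuration involved has weight at least $2^{-S-o(P)}$. Hence
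$$|\mathcal Y|\le2^{S+o(P)}\max_e\mu(\mathcal Y-e)\qquad(\mathcal Y\subset\mathcal F).\tag{2}$$

A tuple $n^1,\dots,n^k$ is *$\epsilon$-generic* if, for every $\tau\in\{0,1\}^k$, the proportion of $j\in\mathcal M$ with $(n_j^1,\dots,n_j^k)=\tau$ is within $\epsilon$ of $p^{|\tau|}(1-p)^{k-|\tau|}$. It is *typical* if it is $N^{-1/4}$-generic. Two distinct elements of equal parity are *close* at $t$ if $|E_n(t)-E_{n'}(t)|\le2^{P-S}$. They are *transversal* at $t$ if $|E_n'(t)-E_{n'}'(t)|>2^{-\ell_0}$.

**Theorem 3.** *For all $t\in\Omega$ outside a set of measure $2^{-P/5}|\Omega|$, there is a set $\mathcal X_t\subset\mathcal F$ with $|\mathcal X_t|\le2^{S-P/5}$ such that every element of $\mathcal F\setminus\mathcal X_t$ is typical, and every close pair in $\mathcal F\setminus\mathcal X_t$ is typical and transversal.*

For $b>0$, put $\delta=b/\rho(\bar E)$ and $w_\delta(x)=\delta^{-2}(\delta-|x|)_+$. Let
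$$\mathcal R(A,b)=\sum\frac{w_\delta(E_n-E_{n'})}{\rho(E_n)\rho(E_{n'})},$$
summed over ordered pairs of distinct $n,n'\in\{0,1\}^N\setminus\mathcal X_t$ of a given parity with energies in $\bar E+A$.

**Theorem 4.** *Fix $A$, $b$ and $\epsilon>0$. Then $\mathcal R(A,b)\le|A|+\epsilon$ for all $t\in\Omega$ outside a set of measure $N^{-6}|\Omega|$.*

The tools for Theorem 3 are collected in §§5–7, and its proof is in §8. Theorem 4 follows in §9. In §§10–11 we pass from these two statements about pairs to Theorems 2 and 1.

**§5.** We first show that $g_\eta$ is rarely very small as a function. Write $\|g\|=\max_{|t|\le1/2}|g(t)|$.

**Lemma 1.** *Consider non-zero integer vectors $\eta$ with $|\eta_j|\le2$, and with $|\eta_0|\le1$ if $J=1$.*

*(i) If $\eta$ is supported in $[1,B]$ with $B\le N/3$, then $\|g_\eta\|\ge2^{-P\sqrt B}$.*

*(ii) At most $5^{\sqrt N}$ such vectors with even sum satisfy $\|g_\eta\|\le2^{-N^{0.56}}$. Each of them has at least $N^{0.55}$ non-zero entries.*

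*Proof.* In (ii), $\eta_0\neq0$ would make $g_\eta(0)$ an odd integer. So the mode $0$ does not occur in either part. Put $\hat\eta(m)=\sum_j\eta_j\cos m\kappa_j$. We claim that
$$|\hat\eta(m)|\le N^{C(m+1)}\|g_\eta\|\qquad(0\le m\le N^{2/3}).\tag{3}$$
The Taylor coefficients $c_{kl}$ of $F$ are bounded for $k+l\le N^{2/3}$, and $c_{00}=1$. Moreover $F(a,0)=(1+x)^{1/2}$, where $x=a(1+x)^{\pm1/(2M)}$. Lagrange inversion gives
$$|c_{m0}|=\frac1{2m}\left|\binom{-\frac12\pm\frac m{2M}}{m-1}\right|\ge\frac1{8m^2}\qquad(1\le m\le N^{2/3}).$$
The coefficient of $t^m$ in $g_\eta$ is $\sum_{k+l=m}c_{kl}\hat\eta(k-l)$, so (3) follows by induction on $m$.

(i) We use Chebyshev polynomials, as in [4]. Let $j$ be the largest index in the support. If $j=1$ then $|\hat\eta(0)|\ge1$. Otherwise let $Q$ be the Chebyshev polynomial of degree $m=\lceil C\sqrt B\log N\rceil$ for the interval $[\cos\kappa_{j-1},1]$, normalised to have maximum $1$ there. The distance of $\cos\kappa_j$ from this interval is at least $c/B$ times its length. Thus $|Q(\cos\kappa_j)|\ge3N$, and $|\sum_i\eta_iQ(\cos\kappa_i)|\ge1$. The Fourier coefficients of $Q(\cos\kappa)$ are at most $N^{Cm}$. Now (3) gives $\|g_\eta\|\ge N^{-Cm}$, which suffices.

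(ii) Let $m=\lceil N^{0.55}\rceil$. By (3), $|2\hat\eta(r)|\le2^{-N^{0.56}/2}$ for $0\le r\le m$. In particular $\hat\eta(0)=0$.

Let $d\le m$ divide $2M$. The product of the numbers $2\hat\eta(dr)$ over the reduced residues $r$ modulo $2M/d$ is the norm of a cyclotomic integer. Each factor is at most $4N$ in modulus. By the sieve of Eratosthenes, at least $N^{-0.01}m/d$ of these residues lie in $[1,m/d]$. The norm is therefore at most $2^{-N^{1.1}/(2d)}(4N)^{2M/d}<1$ in modulus, and all its factors vanish.

So $\hat\eta(r)=0$ whenever $\gcd(r,2M)\le m$. This leaves at most $\sqrt N$ residues $r$ modulo $2M$. Hence $\eta$ lies in a fixed space of dimension at most $\sqrt N$, which gives the count. Finally, $\hat\eta(0)=\dots=\hat\eta(m)=0$ forces more than $m$ non-zero entries, by Vandermonde's determinant. ∎

**Lemma 2.** *Let $s>0$ and $r\le\ell_0$. Suppose that $|g_\eta|\le2^{-s}$ on $r$ discs of radius $2^{-\ell_0}$, whose centres lie in $T$ at mutual distance at least $2^{-P}$. Then $\|g_\eta\|\le N^22^{-crs/(\ell_0P)}$.*

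*Proof.* Fix a disc about $0$ of radius less than $1$ which contains $T$ and $\{|t|\le1/2\}$ in its interior. Let $U$ be the sum of its Green functions with poles at the $r$ centres. Then $U\le2\ell_0P$ on the small circles, and $U\ge cr$ for $|t|\le1/2$. Outside the small discs, the maximum principle gives $\log_2|g_\eta|\le2\log_2N-sU/(2\ell_0P)$. ∎

**§6.** Next we need a local limit theorem on scales finer than any power of $N$.

**Lemma 3.** *Let $t\in T$, and let $I,I'$ be intervals with lengths in $[2^{-P^{21}},1]$.*

*(i) If $I$ is within $\log^2N$ of $\bar E$, the number of $n\in\{0,1\}^N$ of a given parity with $E_n\in I$ is $(1+o(1))\int_I\rho$, uniformly.*

*(ii) If $\mu$ is the Gibbs measure at any point of $T$, then $\mu(E_n(t)\in I,\ E_n'(t)\in I')\le C|I||I'|$.*

*Proof.* Let $|x|_{\mathbb Z}$ denote the distance from $x$ to $\mathbb Z$, and put $\phi(\kappa)=\xi_0\omega(t,\kappa)+\xi_1\partial_t\omega(t,\kappa)$. We claim that, for $1/8\le|\xi|\le2^{P^{22}}$ and $\vartheta\in\mathbb R$,
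$$\sum_{j=1}^{M-1}|\phi(\kappa_j)+\vartheta|_{\mathbb Z}^2\ge\sqrt N.\tag{4}$$

The function $\phi$ is analytic in a fixed strip. Up to an error $N^{-10}$, we may therefore replace it by its Fourier sum of degree $D=P^{23}$. As $N\to\infty$, $\omega$ tends to $\omega_\infty=|1+te^{i\kappa}|$, and $2t\,\partial_t\omega$ tends to $\omega_\infty-(1-t^2)/\omega_\infty$. These limits are linearly independent modulo constants, so $\sum_{m\ne0}|\hat\phi(m)|^2\ge c$.

By the pigeonhole argument of Bloch and Pólya [2], there is a non-zero polynomial $\zeta(z)=\sum_{a<B}\zeta_az^a$, with $B=P^{45}$ and $\zeta_a\in\{0,\pm1\}$, which vanishes to order at least $r=P^{22}$ at $z=1$. Indeed, the first $r$ moments of a subset of $\{0,\dots,B-1\}$ take fewer than $2^B$ values. Put
$$G(y)=\sum_{|m|\le D}|\hat\phi(m)|^2|\zeta(e^{imy})|^2,\qquad\theta=\frac1{100D}.$$
Since $|\zeta(e^{iy})|\le B(B|y|)^r$, we have $G<\theta$ on $[0,N^{-1/2}]$. The mean of $G$ is at least $c$, so $G$ first reaches $\theta$ at some $Y\in[N^{-1/2},\pi]$. Markov's polynomial inequality in the variable $\cos y$ gives $|G'|\le C(DB)^2\theta/Y$ on $[0,Y]$. Hence $\theta/2\le G(y)\le\theta$ for some $y\in\frac\pi M\mathbb Z$.

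The trigonometric polynomial $\sum_a\zeta_a\phi(\kappa+ay)$ has mean square $G(y)$, and so has modulus at most $\sqrt{(2D+1)\theta}<1/2$. Using $\sum\zeta_a=0$, we find
$$M\theta\le\sum_{j\bmod2M}\Big|\sum_a\zeta_a\phi(\kappa_j+ay)\Big|_{\mathbb Z}^2\le B^2\sum_{j\bmod2M}|\phi(\kappa_j)+\vartheta|_{\mathbb Z}^2.$$
As $\phi$ is even, this proves (4).

By independence, the $\mu$-mean of $\exp(2\pi i(\xi_0E_n+\xi_1E_n'+\vartheta\sum_jn_j))$ has modulus at most $\exp(-c\sum_j|\phi(\kappa_j)+\vartheta|_{\mathbb Z}^2)$. This is at most $e^{-c\sqrt N}$ in the range of (4). Part (ii) follows by integrating a Fejér majorant of $I\times I'$.

For (i), detect the parity with $\vartheta\in\{0,\frac12\}$, and use Selberg's majorant and minorant of $I$ with Fourier support in $|\xi_0|\le N/|I|$. The range $|\xi_0|\ge1/8$ is negligible by (4). For $|\xi_0|\le1/8$ the term $\vartheta=\frac12$ is $O(e^{-cN})$. The term $\vartheta=0$ is bounded by $e^{-cN\xi_0^2}$, and is asymptotically Gaussian on the scale $1/v\asymp N^{-1/2}$. The set in question thus has $\mu$-measure $(1+o(1))|I|/(2\sqrt{2\pi}\,v)$. Applying this to short subintervals and dividing by the weight $e^{-\beta E}/Z$ gives (i). ∎

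**§7.** We come to the tangencies. Bounds for tangencies of fixed order are due to Wolff [20] and Zahl [21], and Käenmäki, Orponen and Venieri [10] used Wolff's bounds to obtain results for almost every parameter. In our problem the order grows like a power of $N$, so we need explicit constants. We combine the lifting of curves to jet space [7, 21] with Guth's use of polynomial bisection [9].

For $\gamma:\mathbb R\to\mathbb R^k$ and an interval $U$ of length $2\tau$, put
$$D_U(\gamma)=\max_{x_1,\dots,x_k\in U}|\det(\tau\gamma'(x_1),\dots,\tau\gamma'(x_k))|.$$
Let $\Pi_0,\Pi_1,\dots$ be the orthonormal Legendre polynomials on $[-1,1]$. For $a<k$, let $c_a$ be the polynomial of degree less than $k$ with $c_a(\frac d{du})\frac{u^{k-1}}{(k-1)!}=\Pi_a(u)$. With $\tau=2^{-\ell}$, define the lift
$$\Gamma_{k,\ell}f=\big(c_a(\tau\tfrac d{dx})f\big)_{0\le a<k}.$$
If $g$ is a polynomial with $g(t)\neq0$, its *exponents* at $t$ are the numbers $\lambda_1\ge\lambda_2\ge\dots$ such that the zeros of
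$$G(z)=\sum_bg^{(b)}(t)z^b$$
have moduli $2^{-\lambda_i}$. Informally, $g$ behaves like a polynomial of degree $k$ on the scale $2^{-\ell}$ when $k$ exponents exceed $\ell$.

**Lemma 4.** *Let $g$ be real of degree at most $N$. Suppose that exactly $k\ge1$ exponents exceed $\ell+P$, and exactly $w$ lie in $[\ell-P,\ell+P]$. Put $\Delta=|g(t)|\prod_{i\le k}2^{\lambda_i-\ell}$ and $U=[t-\tau,t+\tau]$. Then*
$$\max_U\|\Gamma_{k,\ell}g\|_\infty\le2^{2(w+1)P}\Delta,\qquad D_U(\Gamma_{k,\ell}g)\ge2^{-(k+w)(w+1)P}\Delta^k.$$

*Proof.* Use the variable $u=(x-t)/\tau$. Let $\partial$ be differentiation and $\mathcal I$ integration from $0$. Let $\alpha_i$ be the zeros of $G(\tau z)$, so that $|\alpha_i|=2^{\ell-\lambda_i}$. Taylor's formula reads $g=G(\tau\mathcal I)1$. Since $\partial\mathcal I$ is the identity, this gives $g=\Delta'\Psi_1\Psi_2\mathcal I^k1$, where $|\Delta'|=\Delta$ and
$$\Psi_1=\prod_{i\le k}(1-\alpha_i\partial)\prod_{i>k+w}(1-\mathcal I/\alpha_i),\qquad\Psi_2=\prod_{k<i\le k+w}(1-\mathcal I/\alpha_i).$$
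For $b\le k$ we have $\partial^b\mathcal I^m\mathcal I^k1=\mathcal I^m\partial^b\mathcal I^k1$. The components of the lift are therefore $\Delta'\Psi_1\Psi_2\mathcal I\Pi_a$, and their derivatives are $\Delta'\Psi_1\Psi_2\Pi_a$.

On polynomials of degree at most $N$ in $L^2[-1,1]$, we have $\|\mathcal I\|\le1$ and $\|\partial\|\le CN^2$. So $\Psi_1$ changes norms by at most a factor $2$, and $\|\Psi_2\|\le2^{(P+1)w}$. The first bound follows, because the supremum of such a polynomial is at most $N+1$ times its norm.

Let $\Theta$ be truncation to degree less than $k$, acting on polynomials of degree less than $k+w$. Its norm is at most $C^{k+w}$, and it is the identity on a subspace of codimension $w$. So it expands $k$-dimensional volumes by at most $C^{(k+w)w}$. But $\Theta\Psi_2$ is unipotent on polynomials of degree less than $k$. The square root of the Gram determinant of the $\Psi_1\Psi_2\Pi_a$ is thus at least $2^{-k}C^{-(k+w)w}$. This Gram determinant equals $\frac1{k!}\int_{[-1,1]^k}|\det(\Psi_1\Psi_2\Pi_a(u_i))|^2du$, which gives the second bound. ∎

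For discrete random variables $X,Y$, we write $\mathbb P(X)$ and $\mathbb P(X\mid Y)$ for the probability and the conditional probability of the values actually taken.

**Lemma 5.** *Let $1\le k\le N$ and $V,L,R\ge1$. Let $\gamma_n:\mathbb R\to\mathbb R^k$ be polynomial curves of degree at most $N$. Let $(n,n',I)$ be a random triple with finitely many values, where $I$ is a dyadic interval of fixed length $\tau$. Suppose that the following hold on a set $\mathcal A$ of its values:*

*(a) $\mathbb P(I\mid n)\le1/R$ and $\mathbb P(I\mid n')\le1/R$;*

*(b) on some interval $U\supset I$ of length $2\tau$, the curve $g=\gamma_n-\gamma_{n'}$ satisfies $\|g\|_\infty\le1$ and $D_U(g)\ge1/V$;*

*(c) the cell $(I,\lfloor\gamma_n(t_I)\rfloor)$ takes at most $L$ values.*

*Then $\mathbb P(\mathcal A)\le N^{12}(VL)^{1/(k+1)}/R$.*

*Proof.* Fix a triple in $\mathcal A$. By Markov's polynomial inequality, the determinant in $D_U(g)$ has modulus at least $1/(2V)$ on a cube in $U^k$ of side $\tau/(2N^3)$. Take $(x_1,\dots,x_k)$ uniformly in this cube, and put
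$$\xi=\sum_{i=1}^k\big(g(x_i)-g(t_I)\big).$$
By Bézout's theorem, each value of $\xi$ has at most $N^k$ preimages in the cube. So $\xi$ has a density bounded by $2V(2N^4)^k$. The same bound holds for its density $\sigma$ conditional on $\mathcal A$ and on the cell.

For each cell let $q$ be the cube of side $N^3$ centred at $\lfloor\gamma_n(t_I)\rfloor$. Convolution with $\sigma$, from $L^2(q)$ to $L^2(\mathbb R^k)$, has squared Hilbert–Schmidt norm at most $N^{3k}\|\sigma\|_\infty$. It therefore has norm at most $1/2$ on a subspace of codimension at most $N^{8k}V$.

Let $d$ be the least integer with $d^{k+1}>N^{8k}VL$. Consider the unit sphere of real polynomials $Q(x,y)$, $y\in\mathbb R^k$, of degree less than $d$ in each variable. By the Borsuk–Ulam theorem, we can choose $Q$ so that $\tanh(Q(t_I,\cdot)/\epsilon)$ lies in the above subspace for every cell. Let $\epsilon\to0$ and pass to a limit point $Q\ne0$. Then $\operatorname{sgn}Q(t_I,\cdot)$ lies in the subspace unless $Q(t_I,\cdot)\equiv0$. The latter happens for fewer than $d$ intervals $I$. Removing them from $\mathcal A$ costs probability at most $d/R$, and leaves a set $\mathcal A'$.

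Condition on a cell of $\mathcal A'$, and take $y$ independently and uniformly in $q$. For $\phi=1_q\operatorname{sgn}Q(t_I,\cdot)$ we have $\mathbb E\,\phi(y)\phi(y+\xi)\le1/2$. Also $y+\xi\notin q$ with probability at most $2/N$. So $Q(t_I,y)$ and $Q(t_I,y+\xi)$ have opposite signs with probability at least $1/5$.

Let $y=y_0,y_1,\dots,y_k=y+\xi$ be the partial sums. Join $(t_I,y_{i-1})$ to $(t_I,y_i)$ as follows. First follow the graph of $\gamma_n+y_{i-1}-\gamma_n(t_I)$ from $t_I$ to $x_i$. Then return along the graph of $\gamma_{n'}+y_i-\gamma_{n'}(t_I)$. If the signs are opposite, $Q$ vanishes on one of these $2k$ arcs.

Given the triple and the $x_i$, each of the $2k$ translation vectors is uniform on a cube of side $N^3$ inside
$$\mathcal Z=[-\tfrac12N^3-3N,\ \tfrac12N^3+3N]^k.$$
That cube has at least half the volume of $\mathcal Z$. Let $\psi(n,I)$ be the proportion of $z\in\mathcal Z$ for which $Q(x,\gamma_n(x)+z)$ has a zero in the tripled interval $3I$. For almost every $z$ this polynomial in $x$ has at most $2N^2d$ zeros, so $\sum_I\psi(n,I)\le8N^2d$. By (a),
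$$\tfrac15\mathbb P(\mathcal A')\le2k\,\mathbb E\big[1_{\mathcal A}\,(\psi(n,I)+\psi(n',I))\big]\le32N^3d/R.$$
Since $d\le2N^8(VL)^{1/(k+1)}$, the lemma follows. ∎

**§8.** *Proof of Theorem 3.* Let $f_n$ be the Taylor polynomial of $E_n$ of degree $N$ at $t_\Omega$. On the disc $|t-t_\Omega|\le2/N$, it approximates $E_n$ and its first derivative to within $N^{-N/2}$. On $\Omega$ we have $|f_n^{(b)}|\le CN(CN)^b$.

By Hoeffding's inequality and (2), at most $2^Se^{-cN^{1/4}}$ elements of $\mathcal F$ are atypical. In the same way, at most $2^{2S}e^{-cN^{1/4}}$ pairs are atypical. Since $f_n-f_{n'}$ has at most $N$ intervals of monotonicity, a given pair is close and transversal on a set of measure at most $CN2^{P-S+\ell_0}$. So the mean number of atypical close transversal pairs is at most $2^Se^{-cN^{1/4}}$. We put their members, and all atypical elements, in $\mathcal X_t$.

For each $t$ choose, by a fixed rule, a maximal collection of disjoint pairs that are close and not transversal. We put their members in $\mathcal X_t$ too. By maximality, $\mathcal F\setminus\mathcal X_t$ then has the required properties, and it remains to bound $|\mathcal X_t|$.

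Let $\nu$ be the product of counting measure and Lebesgue measure on $\mathcal F\times\Omega$, divided by $2^S|\Omega|$. Its total mass is at most $2^{o(P)}$. Let $\mathcal B$ be the set of $(n,t)$ such that $n$ belongs to a chosen pair $\{n,n'\}$ at $t$. The involution $(n,t)\mapsto(n',t)$ of $\mathcal B$ preserves $\nu$. By Markov's inequality it suffices to prove $\nu(\mathcal B)\le2^{-P/2}$. Assume the contrary. We may then discard subsets of $\mathcal B$ of measure at most $2^{-P+o(P)}$.

*Step 1: the initial cells.* For $(n,t)\in\mathcal B$ put $g=f_n-f_{n'}$, and define the integer $s$ by
$$2^{-s-1}<\max_b\,2^{-b\ell_0}|g^{(b)}(t)|\le2^{-s},$$
with $s=\infty$ if $g=0$. The pair is close and not transversal, so $s\ge2\ell_0-P$.

If $s>N^{0.6}$, Lemma 2 with $r=1$ shows that $n-n'$ is one of the vectors in Lemma 1(ii). Each such vector prescribes at least $N^{0.55}-2$ occupation numbers. By (2), these points may be discarded.

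For the remaining points, Markov's polynomial inequality gives $\max_\Omega|g|\ge2^{-N}$. By Remez's inequality, such a $g$ satisfies $|g|\le2^{-N^3}$ only on a set of measure at most $8\cdot2^{-N^2}|\Omega|$. Summing over all pairs, we may assume that $|g(t)|>2^{-N^3}$.

For given $s$, define the *initial cell* $\mathcal C_0$ of $(n,t)$ as follows. It consists of the dyadic interval $I_0\ni t$ of length $2^{-\ell_0}$, and the cube containing $(2^{-b\ell_0}f_n^{(b)}(t_{I_0}))_{0\le b\le N}$ in a grid of side $2^{P-s}$. These vectors for $n$ and $n'$ differ by at most $3\cdot2^{-s}$ in each entry, so a randomly translated grid separates them with probability $O(N2^{-P})$. We may thus assume that $n$ and $n'$ have the same initial cell.

Put
$$\Phi=\begin{cases}1.4\,s&\text{if }s\le P^{20},\\ \min(s^2,N)/P^{19}&\text{if }s>P^{20}.\end{cases}$$
Call an initial cell *heavy* if it contains more than $2^{S-\Phi}$ elements of $\mathcal F$. We show that heavy cells may be discarded. If $s\le P^{20}$ there are none, since Lemma 3(ii) and (2) bound the number of elements by $2^{S-2s+\ell_0+3P}$.

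Let $s>P^{20}$. There are at most $2^{\Phi+P}$ heavy cells over each $I_0$. Put $B=\lfloor\min(s^2/P^6,N/3)\rfloor$, and fix $e$ and all occupation numbers outside $[1,B]$. Two distinct completions cannot share their initial cells over $\ell_0$ intervals with $2^{-P}$-separated left endpoints. Otherwise Lemma 2 would give $\|g_\eta\|\le N^22^{-cs/P}<2^{-P\sqrt B}$ for their difference $\eta$, contrary to Lemma 1(i).

Each completion has conditional probability at most $2^{-cB}$. Let $x$ be the proportion of intervals $I_0$ over which it lies in a heavy cell. Choosing $\ell_0$ intervals independently, and requiring that they be separated and all heavy, gives
$$\mathbb E\,(x-5\ell_0N2^{-P})_+^{\ell_0}\le2^{(\Phi+P)\ell_0-cB}.$$
Hence $\mathbb Ex\le5\ell_0N2^{-P}+2^{\Phi+P-cB/\ell_0}\le2^{-P+o(P)}$. By (2), summed over the fewer than $N$ values of $s$, we may assume that no point of $\mathcal B$ has a heavy initial cell.

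*Step 2: the scales.* Let $\lambda_i$ be the exponents of $g$ at $t$. The lower bound for $|g(t)|$ gives $\lambda_1\le2N^3$. We have $|G|\le N^2$ on $|z|=2^{-\ell_0/2}$, while $\max|G|\ge2^{-s-1}$ on $|z|=2^{-\ell_0}$. Each zero with $\lambda_i\ge\ell_0-P$ has a Blaschke factor, for the larger disc, of modulus at most $2^{P+2-\ell_0/2}$ on the smaller circle. The number of such zeros is therefore at most
$$K=\lceil4s/\ell_0\rceil\le N^{0.6}.$$
The factorisation of $G$ gives $2^{-s-1}\le|g(t)|\prod_i(1+2^{\lambda_i-\ell_0})$. Since the pair is close,
$$\sum_i(\lambda_i-\ell_0)_+\ge S-s-K-2P.\tag{5}$$

We now choose integers $\ell_0<\ell_1<\dots<\ell_r$. Let $k_j,w_j,\Delta_j$ be the quantities of Lemma 4 at $\ell=\ell_j$, so that $k_j+w_j\le K$. We will arrange that all $k_j\ge1$, and that
$$\Sigma:=\sum_{j=1}^rk_j(\ell_j-\ell_{j-1})\ge S-s-O(\mathcal E),\qquad KP\sum_{j=1}^r(w_j+1)=O(\mathcal E),\tag{6}$$
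where $\mathcal E=K^2P^2$ if $s\le\sqrt N$, and $\mathcal E=N^{0.95}$ otherwise. In particular $r\ge1$.

Given a set of indices $\mathcal K$ and an integer $a\ge0$, take for $\ell_1,\dots,\ell_r$ the distinct numbers $\lfloor\lambda_i\rfloor-P-1-a$, $i\in\mathcal K$, that exceed $\ell_0$. Let $i'$ be the least element of $\mathcal K$ with $i'\ge i$. Interchanging the order of summation gives
$$\Sigma\ge\sum_i(\lambda_{i'}-\ell_0)_+-K(a+P+2),$$
where missing exponents contribute zero.

If $s\le\sqrt N$, take all indices and $a=0$. Each exponent is within $P$ of at most $2P+1$ integers, so $\sum_j(w_j+1)\le K(2P+2)$. Together with (5), this gives (6).

If $s>\sqrt N$, take $\mathcal K=\{\lceil(1+\epsilon)^m\rceil:m\ge0\}$ with $\epsilon=N^{-0.05}$. Then $i'\le(1+\epsilon)i$. As the exponents decrease, replacing $i$ by $i'$ preserves at least a fraction $1-2\epsilon$ of the sum in (5). At most $N^{0.05}P$ elements of $\mathcal K$ lie in $[1,K]$. Averaging over $0\le a\le N^{0.35}$, we find an $a$ with $\sum_jw_j\le3N^{0.3}P^2$. This gives (6) again.

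*Step 3: the iteration.* Put $b_j=\lceil\log_2\Delta_j\rceil$, so that $|b_j|\le N^5$. By pigeonholing we first fix $s$ and $r$, and then all $(\ell_j,k_j,w_j,b_j)$. This costs a factor at most $N^{2+12r}$ in measure. Set
$$\gamma_n^j=2^{-b_j-3(w_j+1)P}\,\Gamma_{k_j,\ell_j}f_n+z_j,$$
with constant vectors $z_j$, and let $I_j\ni t$ be the dyadic interval of length $2^{-\ell_j}$. By Lemma 4, these curves satisfy (b) of Lemma 5 with $V_j=2^{5K(w_j+1)P}$, and $\|\gamma_n^j(t_{I_j})-\gamma_{n'}^j(t_{I_j})\|_\infty\le2^{-P}$.

Choosing the $z_j$ at random, we find a subset of measure $\alpha\ge2^{-(r+1)P}$ on which $\lfloor\gamma_n^j(t_{I_j})\rfloor=\lfloor\gamma_{n'}^j(t_{I_j})\rfloor$ for all $j$. Let $\mathbb P$ be the normalised restriction of $\nu$ to this subset, and put
$$\mathcal C_j=\big(\mathcal C_{j-1},\,I_j,\,\lfloor\gamma_n^j(t_{I_j})\rfloor\big).$$
Then $\mathcal C_j$ is a function of $(n,I_j)$, and also a function of $(n',I_j)$.

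Let $x_j=2^{\ell_j-\ell_{j-1}}\mathbb P(I_j\mid n,I_{j-1})$, define $x_j'$ likewise with $n'$, and put $y_j=\max(x_j,x_j')$. Outside an event of probability $2^{-P+o(P)}$ we have, for all $j$,
$$x_j\ge2^{-P},\qquad2^{-P}\le2^{S+\ell_j}|\Omega|\,\mathbb P(n,I_j)\le\alpha^{-1},\tag{7}$$
and the same for $n'$. The upper bound always holds. The lower bounds follow by summing the probabilities of the values that violate them. The products $\prod x_j$ and $\prod x_j'$ telescope, and by (7) each is at most $2^P/\alpha$. Since $y_j\le2^Px_jx_j'$,
$$\prod_{j=1}^ry_j\le2^{7rP}.\tag{8}$$

Now apply Lemma 5 conditionally on $\mathcal C_{j-1}$, for each power of two $R\le2^{\ell_j+P}$, with $L=(2^{-P}R)^{k_j+1}/V_j$. We take for $\mathcal A$ the event that (a) holds and $\mathbb P(\mathcal C_j\mid\mathcal C_{j-1})\ge1/L$. It is empty if $L<1$, and otherwise has probability at most $N^{12}2^{-P}$. There are at most $N^5$ pairs $(j,R)$. So there is a point at which (7) and (8) hold and, for every $j$,
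$$\mathbb P(\mathcal C_j\mid\mathcal C_{j-1})\le V_j\big(2^{P+1}y_j\,2^{\ell_{j-1}-\ell_j}\big)^{k_j+1}.$$
Multiply these inequalities, using $2^{P+1}y_j\ge1$, $k_j\le K$, (6) and (8). The result is
$$\mathbb P(\mathcal C_r)\le2^{-\Sigma-(\ell_r-\ell_0)+O(\mathcal E)}\,\mathbb P(\mathcal C_0).$$
By (7), $\mathbb P(\mathcal C_r)\ge\mathbb P(n,I_r)\ge2^{-P-S-\ell_r}/|\Omega|$. As $\mathcal C_0$ is not heavy, $\mathbb P(\mathcal C_0)\le\alpha^{-1}2^{-\Phi-\ell_0}/|\Omega|$. Thus $\Sigma+\Phi\le S+O(\mathcal E)$, and (6) yields
$$\Phi\le s+O(\mathcal E).$$
For $s\le\sqrt N$ we have $\mathcal E=O(s^2/P^{22})$. For $\sqrt N<s\le N^{0.6}$ we have $\mathcal E=N^{0.95}$. In each case this contradicts the definition of $\Phi$. ∎

**§9.** *Proof of Theorem 4.* We move the pairs to a higher energy, where the diagonal terms are negligible. Let $m=\lceil\log^{3/2}N\rceil$. Choose a compactly supported Lipschitz function $\psi\ge0$, equal to $1$ near $A$, with $\int\psi^2<|A|+\epsilon/2$. For $n\in\{0,1\}^N$ whose parity is the given one plus $m$, put
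$$a_n=\psi\big(E_n-\bar E-m(1+t)\big)/\rho(E_n).$$
Let $\mathcal R_1$ be the sum of $a_na_{n'}w_\delta(E_n-E_{n'})$ over transversal pairs. Let $\mathcal R_2$ be the sum over all pairs, including $n=n'$, with $\delta$ replaced by $\delta'=2^{-3\ell_0}$.

Let $t$ be as in Theorem 3. Each pair contributing to $\mathcal R(A,b)$ is typical and transversal. Fill $m$ of its common empty modes in $\mathcal M$. There are $(1+o(1))((1-p)^2|\mathcal M|)^m/m!$ ways of doing so, and each resulting pair arises at most $(1+o(1))(p^2|\mathcal M|)^m/m!$ times. The function $E_n-E_{n'}$ is unchanged. Both energies increase by $m(1+t)+o(1)$, so the weight is multiplied by $(1+o(1))(p/(1-p))^{2m}$. Therefore
$$\mathcal R(A,b)\le(1+o(1))\,\mathcal R_1.\tag{9}$$

Put $\sigma=\sum_na_n\delta_{E_n}$, and let $u_\delta$ be the uniform density on $[0,\delta]$. By Lemma 3(i), $\sigma*u_{\delta'}$ is bounded, and
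$$\mathcal R_2=\|\sigma*u_{\delta'}\|_2^2=\int\psi^2+o(1).\tag{10}$$
Let $\sigma'$ be $\sigma$ with the elements of $\mathcal X_t$ removed. The mass removed is $O(2^{-P/5})$, so $\|\sigma'*u_{\delta'}\|_2^2=\mathcal R_2+O(2^{-P/5})$. Since $u_{\delta'}$ is at most $1+\delta/\delta'$ times an average of translates of $u_\delta$, we have $\|\sigma'*u_{\delta'}\|_2\le(1+\delta/\delta')\|\sigma'*u_\delta\|_2$. In $\|\sigma'*u_\delta\|_2^2$ the diagonal contributes $O(e^{-\beta m})$, and all other contributing pairs are transversal. Hence
$$\mathcal R_1\ge\mathcal R_2-N^{-10}.\tag{11}$$

We next prove the reverse inequality on average. Put $g=E_n-E_{n'}$, and suppose that $|g|<\delta$ and $|g'|>2^{-\ell_0}$ at some point of $\Omega$. Since $g''=O(N)$, the component of $\{|g|<\delta'\}$ containing this point has length $O(2^{-2\ell_0})$. On it, $g'$, $\delta$, $\rho(E_n)$ and $\rho(E_{n'})$ are constant up to factors $1+O(2^{-P})$, and the two values of $\psi$ vary by at most $2^{-P}$. In particular, the integrals of $w_\delta(g)$ and of $w_{\delta'}(g)$ over the component both equal $(1+O(2^{-P}))/|g'|$.

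Sum over components and pairs. By Lemma 3(i), increasing $\psi$ by $2^{-P}$ near its support changes $\mathcal R_2$ by $O(2^{-P})$. The parts of components outside $\Omega$ also contribute $O(2^{-P})$. So
$$\int_\Omega\mathcal R_1\,dt\le\int_\Omega\mathcal R_2\,dt+N^{-10}.$$
On the exceptional set of Theorem 3 we have $\mathcal R_1-\mathcal R_2\ge-C$, and elsewhere (11) holds. It follows that $\int_\Omega(\mathcal R_1-\mathcal R_2)_+\,dt=O(N^{-10})$. Thus $\mathcal R_1\le\mathcal R_2+1/N$ outside a set of measure $O(N^{-9})$, and (9) and (10) complete the proof. ∎

**§10.** Apply the Borel–Cantelli lemma to Theorems 3 and 4, taking both parities, all rational $A,b,\epsilon$, and all $\beta\in N^{-2}\mathbb Z$ in the compact range. Then exhaust the ranges of $t$ and $\beta$. For almost every $t$, each conclusion holds for all large $N$. This defines $\mathcal N$, and we fix such a $t$.

Replacing a given $\beta$ by the nearest point of $N^{-2}\mathbb Z$ changes $\bar E$, and $\log\rho(E)$ near $\bar E$, by $O(1/N)$. This does not affect Theorem 2, so we make this replacement.

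For $i\ge0$ and $u$ uniform in $\bar E+A$, let
$$X_i(u)=\big\{\rho(u)\big(E_n-u-i(1+t)\big)\big\}_n,$$
where $n\in\{0,1\}^N$ has the parity of our sector plus $i$. Thus $X_0$ is the process in Theorem 2. By Lemma 3(i), the intensity of $X_i$ tends to $e^{i\beta(1+t)}$, so each $X_i$ is tight.

Choose $j\in\mathcal M$ uniformly and independently of $u$, and put $u'=u+\omega_j-(1+t)$. The laws of $(u,j)$ and $(u',j)$ differ by $o(1)$ in total variation, and $\rho(u')/\rho(u)\to1$. Up to this last factor, the map $n\mapsto n+e_j$ identifies
$$\{\text{points of }X_i(u)\text{ with }n_j=0\}=\{\text{points of }X_{i+1}(u')\text{ with }n_j=1\}.\tag{12}$$

**Lemma 6.** *Fix $i,k,R$ and $\epsilon>0$. With probability tending to one, every $k$-tuple of distinct configurations contributing to $X_i\cap[-R,R]$ is $\epsilon$-generic.*

*Proof.* With probability $1-o(1)$, no element of $\mathcal X_t$ has energy within $O(2^{-S})$ of $u+i(1+t)$ or of $u+(i+1)(1+t)$. So the cases $k\le2$ follow from Theorem 3. Let $k\ge3$, and assume the lemma for shorter tuples.

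Write $\chi_n(j)=n_j-p$, and let $\langle\cdot\rangle$ denote the average over $\mathcal M$. Put $\theta=\langle\chi_{n^1}\cdots\chi_{n^k}\rangle$. If all proper subtuples are $o(1)$-generic, the pattern $\tau$ has frequency
$$p^{|\tau|}(1-p)^{k-|\tau|}+(-1)^{k-|\tau|}\theta+o(1).$$
We must therefore show that $\theta$ is small. The frequency of $(0,\dots,0,1,1,1)$ is non-negative. Hence that of $(0,\dots,0,1)$ is at least $p(1-p)^{k-3}(1-2p)-o(1)\ge c$.

Suppose that, along a subsequence, there is such a tuple with $|\theta|\ge2\theta_0>0$ with probability bounded below. Call $j$ *active* for $u$ if there are $k-1$ configurations contributing to $X_{i+1}(u)\cap[-2R,2R]$, and an element $z\in\mathcal F$ of the same parity, such that
$$z_j=2,\qquad\rho(u)\,|E_z-u-(i+1)(1+t)|\le2R,$$
and these $k$ elements have $|\theta|\ge\theta_0$. If our tuple has the pattern $(0,\dots,0,1)$ at $j$, then adding $e_j$ to all its members shows that $j$ is active for $u'$. So $j$ is active for $u$ with probability bounded below.

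On the other hand, different active $j$ give different $z$. By Theorem 3, with probability $1-o(1)$ any two of them satisfy $\langle\chi_z\chi_{z'}\rangle=o(1)$. Suppose that $m$ of them belong to the same $k-1$ configurations. The Cauchy–Schwarz inequality, applied to $\sum_z\pm\chi_z$, gives $(m\theta_0)^2\le4m+o(m^2)$, so $m\le8/\theta_0^2$. The number of active $j$ is thus at most $8\theta_0^{-2}|X_{i+1}\cap[-2R,2R]|^{k-1}$. This is tight, whereas $|\mathcal M|\to\infty$, a contradiction. ∎

**§11.** *Proof of Theorem 2.* We follow the idea behind Mecke's characterisation of Cox processes by thinning [15]. Pass to a subsequence along which every $X_i$ converges in distribution, say to $Y_i$. Write $p$ also for its limit, and put $q=p/(1-p)<1$. For continuous, compactly supported $\varphi$ with $0\le\varphi\le1$, let
$$\mathcal G_i(\varphi)=\mathbb E\prod_{x\in Y_i}(1-\varphi(x)).$$
By Lemma 6, the values $n_j$ at the points in a bounded window become independent Bernoulli variables, independent of the positions. So (12) gives $\mathcal G_i((1-p)\varphi)=\mathcal G_{i+1}(p\varphi)$. Hence $\mathcal G_i(z\varphi)=\mathcal G_{i+1}(qz\varphi)$ for $0<z\le1-p$. Both sides are holomorphic in $|z-1|<1$, so the identity holds at $z=1$. By iteration,
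$$\mathcal G_0(\varphi)=\mathcal G_i(q^i\varphi).\tag{13}$$
That is, $Y_0$ is distributed as the independent thinning of $Y_i$ which keeps each point with probability $q^i$.

Let $B$ be a bounded interval, and let $W$ be the number of points of $X_0$ in $B$ that do not come from $\mathcal X_t$. Then $\mathbb EW\to|B|$, and $W=|X_0\cap B|$ with probability $1-o(1)$. Cut $A$ into short pieces, and on each choose a rational $b$ with $|B|<\delta\rho(u)<(1+\epsilon)|B|$. Two given levels both lie in $u+B/\rho(u)$ for a set of $u$ in that piece of measure at most $\delta^2w_\delta(E_n-E_{n'})$. Apply Theorem 4 to slightly enlarged pieces, and let $\epsilon\to0$. This gives
$$\limsup_{N\to\infty}\mathbb E\,W(W-1)\le|B|^2.$$
So $|Y_0\cap B|$ has mean $|B|$ and second factorial moment at most $|B|^2$.

By (13), $q^i|Y_i\cap B|$ then has mean $|B|$ and variance at most $q^i|B|$. Therefore $q^i\sum_{x\in Y_i}\varphi(x)\to\int\varphi$ in probability as $i\to\infty$. Now (13) yields $\mathcal G_0(\varphi)=\exp(-\int\varphi)$, the generating functional of the Poisson process. Since the subsequence was arbitrary, the theorem follows. ∎

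*Proof of Theorem 1.* Put $d_k=\rho(\Lambda_k)(\Lambda_{k+1}-\Lambda_k)$. By Lemma 3(i), the number of levels in $\bar E+A$ is asymptotic to $\int_{\bar E+A}\rho$, and all gaps there are $o(1)$. Consider the $u\in[\Lambda_k,\Lambda_{k+1})$ for which $(u,u+s/\rho(u)]$ contains no level. Their $\rho(u)\,du$-measure is $(d_k-s)_++o(d_k+1)$.

By subdividing $A$, we see that Theorem 2 also holds when $u$ has density proportional to $\rho$. So the average of $(d_k-s)_+$ over the levels in $\bar E+A$ tends to $e^{-s}$. These averages are convex in $s$, so their derivatives converge for $s>0$. This is the assertion, and the case $s=0$ follows by monotonicity. ∎

**§12.** Two questions remain open. The first is the case $\beta=0$, the centre of the spectrum, where most of the $2^N$ levels lie. The arguments of §§9–11 use $p<\frac12$, which says that adding a fermion leads to a denser part of the spectrum. At the centre there is no denser part, and we do not obtain the gap distribution there. The second is to exhibit a specific ratio $h/J\notin\mathcal N$. The proofs in §§10–11 are deterministic, so it would suffice to verify the conclusions of Theorems 3 and 4 at that ratio.
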